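# Large deviations of the KPZ equation on a ring: a proof of the Brunet–Derrida formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2000 Brunet and Derrida used the replica trick to predict the long-time cumulants and large deviations of the KPZ equation on a ring. We compute the moment Lyapunov exponent of every real order, for every circumference. We prove their integral equation at non-integer replica number, determine all long-time cumulants, and prove convergence to the Derrida–Lebowitz scaling function on the whole real line. We embed the continuous-time dynamics in a commuting family of discrete-time dynamics.

## 1. Introduction

Let $Z_t(x)$ solve the Itô stochastic heat equation
$$\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\qquad x\in\mathbb T=\mathbb R/L\mathbb Z,$$
where $\xi$ is space-time white noise and $Z_0$ is deterministic, continuous and positive. Then $\log Z$ solves the KPZ equation. The problem is to compute
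$$E_L(s)=\lim_{t\to\infty}t^{-1}\log\mathbb E\,Z_t(x)^s,\qquad s\in\mathbb R.$$
For a positive integer $s$, this is minus the ground-state energy of $s$ attractive delta bosons. The integer values alone do not determine the function.

### Previous results

**Predictions.** Brunet and Derrida [BD] rewrote the Bethe equations as an integral equation and assumed that it stays valid for non-integer $s$. They deduced formulas for the cumulants. For large $L$ they recovered the scaling function that Derrida and Lebowitz had found for the exclusion process [DL, DA]. Barraquand and Le Doussal [BLD] obtained a functional equation for the cumulants as a limit of exclusion process formulas. They state that neither derivation is rigorous.

**Theorems.** Gu and Komorowski proved a central limit theorem for $\log Z_t(x)$ [GK1]. Dunlap, Gu and Komorowski expressed the limiting variance through Brownian bridges and showed that it has order $L^{-1/2}$ [DGK]. To my knowledge, the rigorous results stop at the first two cumulants. See the survey [GK2] and the November 2026 account in [DLD].

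The limit theorems for periodic exclusion processes [BL, PDL] concern typical fluctuations at $t\asymp L^{3/2}$. On the line, Das and Tsai computed the exponents of order $s>0$ [DT].

### New results

Let $\mu$ be the law of the Brownian bridge $\beta$ on $[0,L]$ from $0$ to $0$. Let $\kappa=\kappa_L(s)$ be the top eigenvalue of the following operator on $L^2(\mu)$:
$$(K_sf)(h)=\int\Big(\int_0^Le^{\beta(x)-h(x)}dx\Big)^sf(\beta)\,\mu(d\beta).$$

**Theorem 1.** For every $L>0$, the function $E_L$ exists and is real analytic on $\mathbb R$.

(a) For each real $s$, the quantity $e^{-tE_L(s)}\mathbb EZ_t(x)^s$ is bounded above and away from zero for $t\ge1$. Hence $t^{-1}\log Z_t(x)$ satisfies a large deviation principle with speed $t$ and rate function $\sup_s(sH-E_L(s))$.

(b) The $k$-th cumulant of $\log Z_t(x)$ is $c_k(L)\,t+O(1)$, where $c_k(L)=E_L^{(k)}(0)$.

(c) For every real $s$,
$$E_L(s)=-\frac s{24}-\frac s{2L}+\int_0^s\partial_L\log\kappa_L(r)\,dr.\tag{1}$$

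**Theorem 2.**

(a) *(The Brunet–Derrida equation.)* Let $c=L/2$. For every real $s\neq0$ there is a smooth even function $B$ with $B(1)=1$ such that
$$B(1+u)-B(1-u)=sc\int_0^ue^{-c(v^2-uv)/2}B(1-v)B(1+u-v)\,dv,$$
$$E_L(s)=\frac{2s}{L^2}\Big(B''(1)-\frac c2-\frac{c^2}{12}-\frac{s^2c^2}6\Big).$$

(b) *(The functional equation.)* Let $s<1$, and put
$$\zeta=\zeta(s)=\frac{s\sqrt{2\pi L}}{\Gamma(1-s)\,\kappa_L(s)}.$$
There are a number $a\in[0,\frac12)$, with $a=0$ if $s\le0$, and an even integrable function $U$, with the sign of $s$ and Gaussian tails, for which the following holds. Let $\varrho$ be the measure on $\mathbb C$ given by Lebesgue measure on $[-a,a]$ plus $U(y)\,dy/2\pi$ at the points $iy$. With $\psi=\Gamma'/\Gamma$, set
$$\Psi(w)=\int\big[\psi(1+w-\eta)+\psi(1-w-\eta)\big]\varrho(d\eta).$$
Then
$$U(y)=-\log\big(1-\zeta e^{-Ly^2/2-\Psi(iy)}\big),\qquad \Psi(a)=\log\zeta+\tfrac12La^2\ \text{ if }a>0,\tag{2}$$
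$$s=\int\varrho(d\eta),\qquad E_L(s)=-\frac s{24}+\frac12\int\eta^2\varrho(d\eta).\tag{3}$$

(c) *(Uniqueness and cumulants.)* For $s<0$, $U$ is the only negative even continuous function with Gaussian tails that satisfies $\int U\,dy/2\pi=s$ and solves (2) with $a=0$ for some $\zeta<0$. Solving (2), with $a=0$, in powers of $z=\zeta e^{-\Psi(0)}$ gives convergent series. Through (3), these series parametrize $E_L$ near $s=0$ and so give every $c_k(L)$.

For $a=0$, equations (2)–(3) are the periodic case of the prediction of [BLD], up to normalization. The first two orders give the values predicted in [BD]:
$$c_1=-\frac1{24}-\frac1{2L},\qquad c_2=\frac1{L^2}\int_0^\infty t^2\coth(t/2)\,e^{-t^2/L}dt.$$

The Derrida–Lebowitz function $\mathcal G:\mathbb R\to\mathbb R$ is defined parametrically by
$$\tau=2\ell+\frac{\mathrm{Li}_{3/2}(z)}{\sqrt{2\pi}},\qquad \mathcal G(\tau)=\frac{\ell^3}3-\frac{\mathrm{Li}_{5/2}(z)}{2\sqrt{2\pi}}.\tag{4}$$
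The first branch is $\ell=0$, $z\le1$. The second is $\ell\ge0$, $z=e^{-\ell^2/2}$.

**Theorem 3.** As $L\to\infty$, uniformly for $\tau$ in compact subsets of $\mathbb R$,
$$L^{3/2}\Big(E_L\big(\tau/\sqrt L\big)+\frac{\tau}{24\sqrt L}\Big)=\mathcal G(\tau)+O(L^{-3/2}).$$
Moreover $L^{(3-k)/2}c_k(L)\to\mathcal G^{(k)}(0)$ for every $k\ge2$. For example, $c_2\sim\sqrt\pi/(4\sqrt L)$ and $c_3\to\pi\big(\frac4{3\sqrt3}-\frac34\big)$.

### Method

Borodin and Corwin [BC] place continuous-time $q$-TASEP in a commuting family of discrete-time dynamics, all acting on the same duality observables. Their geometric step acts on the spectral variables through the polynomial $\prod_j(1-\alpha z_j)$.

We use an analogous structure for the observables $(\int Z\varphi)^s$ with $s$ real. There is then no finite set of spectral variables. The commuting family still exists, and its eigenvalue gives an entire function $Q_s$ that replaces the polynomial.

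Our discrete-time step is a form of the periodic Pitman transform of Corwin, Gu and Sorensen [CGS]. It acts as a Baxter $Q$-operator of the integral type introduced by Pasquier and Gaudin [PG]. Extracting cumulants from a Wronskian relation follows Prolhac's treatment of the exclusion process [P]. The main new step is Proposition 5, which derives both commutativity and the Wronskian relation from one change of variables in a random Riccati equation.

## 2. Notation and standard facts

Let $C_+$ be the set of positive continuous functions on $\mathbb T$. Write $\langle f\rangle=\int_{\mathbb T}f$ and $\langle f,g\rangle=\langle fg\rangle$, and let $\|\cdot\|$ be the supremum norm. Put
$$(Rf)(x)=f(-x),\qquad\sigma(\theta)=2\sinh(\theta/2).$$
Bridges are extended periodically. Let $m$ be the image of $dc\otimes\mu(d\beta)$ under $(c,\beta)\mapsto e^{c+\beta}$. It is a $\sigma$-finite measure on $C_+$, invariant under $R$ and under $Y\mapsto1/Y$.

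For deterministic continuous $\alpha$, the stochastic integrals $\int_0^L\alpha\,d(Y^{\pm1})$ are defined for $m$-a.e. $Y$. They are limits, locally in measure, of Riemann sums with arbitrary deterministic evaluation points. In particular they change sign when both $\alpha$ and $Y$ are reflected. We use versions that are jointly measurable in $(\alpha,Y)$.

We use three known results.

**(S)** The solution $Z$ is continuous and positive, it solves the equation weakly, and $\langle Z_t\rangle$ is a martingale. The propagator over a unit time interval is independent of the past. Its kernel $G$ is continuous, and $\mathbb E\,e^{p\|\log G\|}<\infty$ for all $p$. See [GK1, §4 and Appendix B] and [DGK]. By Doob's inequality, $\mathbb E\sup_{r\le t}\langle Z_r\rangle^s<\infty$ for all real $s$.

**(J)** (Jentzsch; see [Sch, V.6].) For a Hilbert–Schmidt operator with strictly positive kernel, the spectral radius is a positive, algebraically simple eigenvalue with a positive eigenfunction. The rest of the spectrum has smaller modulus. We combine this with perturbation theory for simple eigenvalues [K, Ch. VII].

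**(B)** (Birkhoff [Bi].) Let $d(Z,\tilde Z)=\operatorname{osc}\log(Z/\tilde Z)$. For a positive continuous kernel $G$, put $\Delta=2\log(\max G/\min G)$. Then
$$d(GZ,G\tilde Z)\le\min\{\Delta,\ \tanh(\Delta/4)\,d(Z,\tilde Z)\}.$$

## 3. Commuting discrete-time dynamics

For $\theta\in\mathbb R$ and a bridge $\beta$, define the random linear map
$$(A_\theta Z)(x)=e^{-\beta(x)}\int_0^Le^{\theta(1/2-r/L)}e^{\beta(x-r)}Z(x-r)\,dr.$$
The substitution $r\mapsto L-r$ shows that $RA_\theta R$ has the law of $A_{-\theta}$.

For real $s$, let $\mathcal B_s$ be the space of continuous $F:C_+\to\mathbb R$ with $F(cZ)=c^sF(Z)$ for $c>0$ and $|F(Z)|\le C\langle Z\rangle^s$. Put
$$M_\theta F(Z)=\mathbb EF(A_\theta Z).$$
We have $\|\log(A_\theta Z/\langle Z\rangle)\|\le|\theta|/2+2\|\beta\|$. Hence $M_\theta$ preserves $\mathcal B_s$, and $M_\theta M_{\theta'}F(Z)$ is continuous in $(\theta,\theta')$.

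### A periodic Riccati equation

Let $\alpha\in C_+$, and let $\gamma\in C_+$ or $\gamma\equiv0$. For a standard Brownian motion $W$, consider
$$dh=(\alpha e^{-h}-\gamma e^h)\,dx+dW,\qquad 0\le x\le L.\tag{5}$$
Its solutions are $e^h=y_1/y_2$, where $y$ is a positive solution of
$$y'=\begin{pmatrix}W'/2&\alpha\\ \gamma&-W'/2\end{pmatrix}y.\tag{6}$$
We read (6) as an ordinary differential equation for $(e^{-W/2}y_1,e^{W/2}y_2)$. Its fundamental matrix $N(\alpha,\gamma,W)$ at $x=L$ is continuous in $W$ and has determinant $1$. Its entries are positive if $\gamma\in C_+$.

For $Y\in C_+$, put
$$\Theta(Y)=\langle\alpha/Y+\gamma Y\rangle,$$
$$D_{\alpha,\gamma}(Y)=\exp\Big(-\int\alpha\,d(1/Y)-\int\gamma\,dY-\tfrac12\big\langle(\alpha/Y-\gamma Y)^2\big\rangle\Big).$$

**Lemma 4.** Equation (5) has at most one solution with $h(L)=h(0)$. If $\gamma\in C_+$, this solution always exists, and
$$2\cosh(\Theta/2)=\operatorname{tr}N(\alpha,\gamma,W).$$
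If $\gamma\equiv0$, it exists exactly when $W(L)<0$. In both cases, the law of $Y=e^h$ restricted to the event of existence is
$$(2\pi L)^{-1/2}\,\sigma(\Theta(Y))\,D_{\alpha,\gamma}(Y)\,m(dY).$$

*Proof.* Let $h^c$ be the solution with $h(0)=c$. Linearizing (5) gives
$$\partial_c\big(h^c(L)-c\big)=e^{-\Theta}-1<0.$$
So for each $z$ there is at most one solution $h_z$ with $h(L)-h(0)=z$. By (6), the range of possible $z$ is $\mathbb R$ if $\gamma\in C_+$, and $(W(L),\infty)$ if $\gamma\equiv0$.

For the periodic solution, integrating (5) gives
$$\langle\gamma Y\rangle-\langle\alpha/Y\rangle=W(L).\tag{7}$$
Also $y(0)$ is an eigenvector of $N$, with eigenvalue $y_2(L)/y_2(0)=e^{\langle\gamma Y\rangle-W(L)/2}=e^{\Theta/2}$. This gives the trace formula.

Let $\Phi$ be bounded and continuous on $C[0,L]$ with bounded support, and let $\chi\in C_c(\mathbb R)$. The pathwise change of variables $c\mapsto z$ gives
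$$\int dc\,\mathbb E\big[\Phi(h^c)(1-e^{-\Theta})\chi(h^c(L)-c)\big]=\int dz\,\chi(z)\,\mathbb E[\Phi(h_z);\,h_z\text{ exists}].$$
Let $v=\alpha e^{-h}-\gamma e^h$. Since (5) does not explode, Girsanov's theorem gives the density of $h^c$ with respect to Brownian motion started at $c$. By Itô's formula this density is
$$\exp\Big(\int v\,dh-\tfrac12\int v^2dx\Big)=e^{\Theta/2}D_{\alpha,\gamma}(e^h).$$
Now condition the Brownian motion on its total increment. For a.e. $z$ we obtain
$$\mathbb E[\Phi(h_z);\,h_z\text{ exists}]=\frac{e^{-z^2/2L}}{\sqrt{2\pi L}}\int dc\,\mathbb E\big[\Phi(h)\,\sigma(\Theta)\,D_{\alpha,\gamma}(e^h)\big],$$
where on the right $h(x)=c+\beta(x)+zx/L$.

Both sides are continuous at $z=0$. On the left, $h_z$ is continuous in $z$, and $W(L)\ne0$ almost surely.

On the right, $c$ ranges over a bounded set. Because $\Phi$ has bounded support, we may replace $v$ by a bounded truncation. The integrand is then continuous in probability in $z$. It is also bounded in $L^2$. Indeed, $d\beta$ is a Brownian differential minus $\beta(x)\,dx/(L-x)$, and $\int_0^L|\beta(x)|\,dx/(L-x)$ has Gaussian tails by Fernique's theorem.

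Setting $z=0$ proves the lemma. ∎

### One step

Define
$$p^\pm(Z,Y)=\exp\Big(\mp\int Z\,d(1/Y)-\tfrac12\langle Z^2/Y^2\rangle\Big).$$
Take $\alpha=Z$ and $\gamma\equiv0$ in Lemma 4, and write $-W(x)=\beta(x)+\theta x/L$. Equation (5) becomes $(e^{-W}Y)'=e^{-W}Z$. For $\theta>0$ its periodic solution is $Y=A_\theta Z/\sigma(\theta)$, and $\Theta=\theta$ by (7). Hence, for measurable $\Phi\ge0$,
$$\int p^\pm(Z,Y)\,\Phi\big(\langle Z/Y\rangle,Y\big)\,m(dY)=\int_0^\infty\frac{e^{-\theta^2/2L}}{\sigma(\theta)}\,\mathbb E\,\Phi\Big(\theta,\frac{A_{\pm\theta}Z}{\sigma(\theta)}\Big)d\theta.\tag{8}$$
The case of the minus sign follows from that of the plus sign by reflection.

### Two steps

Put $j_s(\theta)=e^{-\theta^2/2L}\sigma(\theta)^{-s-1}$.

**Proposition 5.** Let $0\le F\in\mathcal B_s$, and let $\chi\ge0$ be measurable. Then
$$\begin{aligned}&\int_0^\infty\!\!\int_0^\infty j_s(\theta_1)j_s(\theta_2)\,\sigma(\theta_1+\theta_2)\,\chi(\theta_1,\theta_2)\,M_{\theta_1}M_{-\theta_2}F(Z)\,d\theta_1d\theta_2\\&\qquad=\sqrt{2\pi L}\int F(X)\,e^{-\langle Z/X\rangle}\;\mathbb E\,\chi\Big(\frac{\Theta-W(L)}2,\frac{\Theta+W(L)}2\Big)\,m(dX),\end{aligned}\tag{9}$$
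where $\Theta>0$ is defined by $2\cosh(\Theta/2)=\operatorname{tr}N(Z,1/X,W)$.

The same identity holds with $M_{-\theta_2}M_{\theta_1}$ on the left. Consequently $M_\theta M_0=M_0M_\theta$ on $\mathcal B_s$ for all real $\theta$.

*Proof.* Apply (8) twice. The left side of (9) equals
$$\iint p^+(Z,Y)\,p^-(Y,X)\,\sigma(\theta_1+\theta_2)\,\chi(\theta_1,\theta_2)\,F(X)\,m(dY)\,m(dX),$$
where now $\theta_1=\langle Z/Y\rangle$ and $\theta_2=\langle Y/X\rangle$.

Summation by parts in the Riemann sums gives $\int Y\,d(1/X)=-\int(1/X)\,dY$ for $m\otimes m$-a.e. $(X,Y)$. Completing the square therefore gives
$$p^+(Z,Y)\,p^-(Y,X)=e^{-\langle Z/X\rangle}D_{Z,1/X}(Y).$$
Integrate over $Y$ using Lemma 4. Since $\theta_1+\theta_2=\Theta$, and $\theta_2-\theta_1=W(L)$ by (7), we obtain (9).

For the opposite order, reflect $Z$, $Y$ and $X$. The same computation gives the right side of (9), with the two arguments of $\chi$ exchanged and with the matrix $N(RZ,1/RX,W)$.

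In that expression replace $W$ by the Brownian motion $\tilde W(x)=W(L-x)-W(L)$. Since $\tilde W(L)=-W(L)$, the arguments of $\chi$ return to their original order. It remains to check that
$$\operatorname{tr}N(R\alpha,R\gamma,\tilde W)=\operatorname{tr}N(\alpha,\gamma,W).$$
Exchanging the two diagonal entries of a $2\times2$ matrix reverses products and preserves the trace. For smooth $W$, this operation takes the coefficient matrix in (6) at $L-x$ to the coefficient matrix for $(R\alpha,R\gamma,\tilde W)$ at $x$. This proves the identity for smooth $W$, and continuity extends it to all $W$.

Since $\chi$ is arbitrary, $M_{\theta_1}M_{-\theta_2}F(Z)=M_{-\theta_2}M_{\theta_1}F(Z)$ for a.e. $\theta_1,\theta_2>0$. By continuity this holds for all $\theta_1,\theta_2\ge0$. ∎

## 4. The common eigenfunction

### Construction

The kernel of $K_s$ is bounded by $e^{|s|(C+\|h\|+\|\beta\|)}$. So $K_s$ is an entire family of Hilbert–Schmidt operators. For real $s$, let $f_s>0$ be the top eigenfunction given by (J), normalized by $\int f_s\,d\mu=1$. Both $\kappa$ and $f_s\in L^2(\mu)$ extend holomorphically to a complex neighbourhood $\mathcal U$ of $\mathbb R$.

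Let $\nu_s$ be the image of $f_s\mu$ under $\beta\mapsto\varphi=e^\beta$, and put
$$F_s(Z)=\int\langle Z,\varphi\rangle^s\,\nu_s(d\varphi).$$
For real $s$,
$$C^{-1}\langle Z\rangle^s\le F_s(Z)\le C\langle Z\rangle^s,\qquad F_s(e^{-h})=\kappa f_s(h).\tag{10}$$

By definition, $M_0F(Z)=\int\langle Z,e^\beta\rangle^sF(e^{-\beta})\,\mu(d\beta)$. So by (J), the solutions of $M_0F=\kappa F$ in $\mathcal B_s$ are exactly the multiples of $F_s$.

Translations and the reflection commute with $M_0$ and fix the function $Z\equiv1$. They therefore leave $F_s$ invariant. By Proposition 5,
$$M_\theta F_s=\Lambda_s(\theta)F_s$$
for some $\Lambda_s(\theta)>0$, and reflection invariance shows that $\Lambda_s$ is even. Define
$$g_s(\theta)=e^{-\theta^2/2L}\Big(\frac\theta{\sigma(\theta)}\Big)^{s+1}\frac{\Lambda_s(\theta)}\kappa.$$
This function is even and positive, $g_s(0)=1$, and
$$j_s(\theta)\Lambda_s(\theta)=\kappa\,\theta^{-s-1}g_s(\theta)\qquad(\theta>0).\tag{11}$$

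We also need regularity. Start from
$$\Lambda_s(\theta)F_s(1)=\mathbb E\int\langle A_\theta1,\varphi\rangle^s\,\nu_s(d\varphi).$$
If $|\operatorname{Im}\theta|<1$, the bracket has argument in $[-\frac12,\frac12]$. Its logarithm is bounded by $C+|\theta|/2+2\|\beta\|+\|\log\varphi\|$. After shrinking $\mathcal U$, it follows that $g_s(\theta)$ is holomorphic on $\mathcal U\times\{|\operatorname{Im}\theta|<1\}$. Locally uniformly in $s$,
$$|g_s(\theta)|\le Ce^{-(\operatorname{Re}\theta)^2/4L}.\tag{12}$$

### The link with the heat equation

**Proposition 6.** Let $s$ be real and put $E=-\frac12s(s-1)g_s''(0)$. Then $\mathbb EF_s(Z_t)=e^{tE}F_s(Z_0)$.

*Proof.* First let $Z\in C_+$ be smooth, so that $-\int Z\,d(1/Y)=\langle Z'/Y\rangle$. Apply (8) with $\Phi(\theta,Y)=\chi(\theta)F_s(Y)$. On the left, write $1/Y=\theta\varphi/\langle Z,\varphi\rangle$ with $\varphi=e^\beta$, so that $m(dY)=\theta^{-1}d\theta\,\mu(d\beta)$. Using (10) and (11), we obtain for $\theta>0$
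$$g_s(\theta)F_s(Z)=\int\langle Z,\varphi\rangle^s\exp\Big(\theta\frac{\langle Z',\varphi\rangle}{\langle Z,\varphi\rangle}-\frac{\theta^2}2\frac{\langle Z^2,\varphi^2\rangle}{\langle Z,\varphi\rangle^2}\Big)\nu_s(d\varphi).$$
Both ratios are bounded by $Ce^{4\|\beta\|}$, and the first is bounded by $\|Z'/Z\|$. So we may differentiate twice at $\theta=0$:
$$g_s''(0)F_s(Z)=\int\langle Z,\varphi\rangle^{s-2}\big(\langle Z',\varphi\rangle^2-\langle Z^2,\varphi^2\rangle\big)\,d\nu_s.$$
Differentiating the identity $F_s(Z(\cdot+x))=F_s(Z)$ twice in $x$ gives
$$\int\Big(s\langle Z,\varphi\rangle^{s-1}\langle Z'',\varphi\rangle+s(s-1)\langle Z,\varphi\rangle^{s-2}\langle Z',\varphi\rangle^2\Big)d\nu_s=0.$$
Combining the last two displays,
$$\int\Big(\frac s2\langle Z,\varphi\rangle^{s-1}\langle Z'',\varphi\rangle+\frac{s(s-1)}2\langle Z,\varphi\rangle^{s-2}\langle Z^2,\varphi^2\rangle\Big)d\nu_s=E\,F_s(Z).\tag{13}$$

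Now let a superscript $\varepsilon$ denote convolution with a smooth, even, nonnegative approximate identity. The process $\langle Z_r^\varepsilon,\varphi\rangle$ has drift $\frac12\langle(Z_r^\varepsilon)'',\varphi\rangle\,dr$ and quadratic variation $\langle Z_r^2,(\varphi^\varepsilon)^2\rangle\,dr$.

Let $T$ be the minimum of $t$ and the first time at which $\|\log Z_r\|\ge n$. Apply Itô's formula to $e^{-Er}\langle Z_r^\varepsilon,\varphi\rangle^s$, take expectations, integrate against $\nu_s$, and use (13). The difference $\mathbb E[e^{-ET}F_s(Z_T^\varepsilon)]-F_s(Z_0^\varepsilon)$ then equals
$$\frac{s(s-1)}2\,\mathbb E\int_0^Te^{-Er}\!\int\langle Z_r^\varepsilon,\varphi\rangle^{s-2}\Big(\langle Z_r^2,(\varphi^\varepsilon)^2\rangle-\langle(Z_r^\varepsilon)^2,\varphi^2\rangle\Big)d\nu_s\,dr.$$
The integrand tends to $0$ as $\varepsilon\to0$ and is bounded by $C_ne^{C\|\log\varphi\|}$. Hence $\mathbb E[e^{-ET}F_s(Z_T)]=F_s(Z_0)$. Let $n\to\infty$, using (10) and (S). ∎

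### Proof of Theorem 1(a) and (b)

By (10) and Proposition 6, $\mathbb E\langle Z_t\rangle^s\asymp e^{tE}$. Also
$$(\min G)\langle Z_t\rangle\le Z_{t+1}(x)\le(\max G)\langle Z_t\rangle,$$
with $G$ independent of $Z_t$. This proves the bounds in (a), with
$$E_L(s)=-\tfrac12s(s-1)g_s''(0).\tag{14}$$
This function is real analytic, so the Gärtner–Ellis theorem gives the large deviation principle.

For (b) we need small complex $s$, and we use Nagaev's spectral method. Write $\hat Z=Z/\langle Z\rangle$. Consider the Banach algebra of bounded $d$-Lipschitz functions on $\{Z\in C_+:\langle Z\rangle=1\}$, and set
$$P_s\phi(Z)=\mathbb E\big[\langle GZ\rangle^s\phi(\widehat{GZ})\big],\qquad\phi_s(Z)=\mathbb E\,(GZ)(x)^s.$$
The functions $\log\langle GZ\rangle$ and $\log(GZ)(x)$ are $1$-Lipschitz and bounded by $C+\|\log G\|$. By (S) and (B), $P_s$ and $\phi_s$ are therefore entire in $s$.

Fact (B) also gives
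$$\operatorname{Lip}(P_0\phi)\le\mathbb E[\tanh(\Delta/4)]\operatorname{Lip}\phi,\qquad\operatorname{osc}(P_0\phi)\le\mathbb E[\Delta]\operatorname{Lip}\phi.$$
Thus the powers of the Markov operator $P_0$ converge exponentially in norm to a projection onto the constants. By perturbation theory, for small $|s|$,
$$P_s^n=\omega(s)^n\big(\Pi_s+O(\rho^n)\big).$$
Here $\rho<1$, the functions $\omega$ and $\Pi_s$ are holomorphic, $\omega(0)=1$, and $\Pi_0\phi_0=1$.

Write $t=r+n+1$ with $r\in[0,1)$. Then
$$\mathbb EZ_t(x)^s=\mathbb E\big[\langle Z_r\rangle^s(P_s^n\phi_s)(\hat Z_r)\big].$$
So on a fixed small disc, and for large $t$, we have $|\omega(s)^{-n}\mathbb EZ_t(x)^s-1|\le\frac12$. Hence $\log\mathbb EZ_t(x)^s=t\log\omega(s)+O(1)$ uniformly on that disc. It follows that $\log\omega=E_L$, and Cauchy's estimates give (b). ∎

## 5. The Wronskian relation

From now on $E=E_L(s)$. For $\operatorname{Re}s<0$, define
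$$Q_s(\lambda)=\frac1{\Gamma(-s)}\int_0^\infty e^{-\lambda\theta}\theta^{-s-1}g_s(\theta)\,d\theta.$$

**Proposition 7.** The function $Q=Q_s(\lambda)$ extends holomorphically to $\mathcal U\times\mathbb C$, and $Q_0\equiv1$. It satisfies
$$Q(\tfrac12+w)Q(\tfrac12-w)-Q(-\tfrac12+w)Q(-\tfrac12-w)=\zeta(s)\,e^{Lw^2/2}.\tag{15}$$
As $|\lambda|\to\infty$ in $\operatorname{Re}\lambda\ge-\frac32$, the function $\lambda^{-s}Q(\lambda)$ has a full asymptotic expansion in powers of $\lambda^{-2}$, locally uniformly in $s$. It begins
$$Q(\lambda)=\lambda^s\big(1-E\lambda^{-2}+O(|\lambda|^{-4})\big).\tag{16}$$

*Proof.* Fix $A\ge2$ and an integer $J$. Write $g_s(\theta)=e^{-A\theta}\sum_{j<J}a_j\theta^j+r(\theta)$, where $r(\theta)=O(\theta^J)$ at $0$. With $(x)_j$ the rising factorial,
$$Q_s(\lambda)=\sum_{j<J}a_j(-s)_j(\lambda+A)^{s-j}+\frac1{\Gamma(-s)}\int_0^\infty e^{-\lambda\theta}\theta^{-s-1}r(\theta)\,d\theta.$$
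This is holomorphic for $\operatorname{Re}s<J$ and $\operatorname{Re}\lambda>-A$. Since $J$ and $A$ are arbitrary, it gives the extension. At $s=0$ it equals $1$.

For an integer $n<J-\operatorname{Re}s$, integrate by parts $n$ times, using (12) and Cauchy's estimates. The last integral is then $O(|\lambda|^{-n})$. Expanding the finite sum gives
$$Q_s(\lambda)\sim\sum_j\frac{g_s^{(j)}(0)}{j!}(-s)_j\,\lambda^{s-j}.$$
The odd terms vanish because $g_s$ is even, and (14) gives (16).

Next let $s<0$ and $w\in\mathbb R$. In (9), take $F=F_s$ and $\chi=e^{w(\theta_2-\theta_1)}$. By (11), the left side is
$$\kappa^2\Gamma(-s)^2\big[Q(-\tfrac12+w)Q(-\tfrac12-w)-Q(\tfrac12+w)Q(\tfrac12-w)\big]F_s(Z).$$
On the right, $\mathbb E\chi=\mathbb Ee^{wW(L)}=e^{Lw^2/2}$, which does not depend on $X$. Writing $X=e^{c-\beta}$ and integrating over $c$ gives
$$\int F_s(X)\,e^{-\langle Z/X\rangle}m(dX)=\Gamma(-s)\,M_0F_s(Z)=\Gamma(-s)\,\kappa\,F_s(Z).$$
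This proves (15) with $\zeta=-\sqrt{2\pi L}/(\kappa\Gamma(-s))$, which is the constant of Theorem 2. The identity theorem extends (15) to all $s$ and $w$. ∎

### Proof of Theorem 2(a)

In a right half-plane, the functions $Q(\lambda\pm1)/Q(\lambda)-1$ are holomorphic and have full asymptotic expansions in $1/\lambda$. They are therefore Laplace transforms of smooth functions on $[0,\infty)$, whose derivatives at $0$ are the coefficients of the expansions. Write
$$\frac{Q(\lambda\pm1)}{Q(\lambda)}=1\pm\int_0^\infty e^{-\lambda x}b(\pm x)\,dx.$$
By Proposition 7, the substitution $\lambda\mapsto-\lambda$ exchanges the two expansions. So $b$ is smooth across $0$. From (16),
$$b(0)=s,\qquad b'(0)=\binom s2,\qquad b''(0)=\binom s3+2E.$$
Multiplying the representations of $Q(\lambda+1)/Q(\lambda)$ and $Q(\lambda)/Q(\lambda+1)$ gives, for $x\ge0$,
$$b(x)-e^{-x}b(-x)=\int_0^xe^{-y}b(-y)\,b(x-y)\,dy.$$
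Set $B(u)=s^{-1}e^{c(u^2-1)/4}\,b(c(u-1))$. The last two displays become the two identities of Theorem 2(a). The integral equation extends to $u<0$ because it is invariant under $u\mapsto-u$.

It remains to prove that $B$ is even. Since $b$ depends continuously on $s$, we may assume that $s\notin\mathbb Z$, so that $\zeta\neq0$. Put
$$T(\lambda)=\frac{e^{-c\lambda}Q(\lambda+1)+e^{c\lambda}Q(\lambda-1)}{Q(\lambda)}.$$
Multiply (15) at $w=\lambda\pm\frac12$ by $e^{\mp c\lambda}$ and subtract. The result is $T(\lambda)=T(-\lambda)$. Equation (15) also shows that $Q(\lambda)$ and $Q(-\lambda)$ have no common zero. Hence $T$ is entire.

By (16) and evenness, $T(\lambda)-2\cosh(c\lambda)=O(e^{c|\operatorname{Re}\lambda|}/|\lambda|)$. By the Paley–Wiener theorem, this difference is the Laplace transform of an even function supported in $[-c,c]$. By the definition of $b$, that function is
$$b(r-c)\mathbf 1_{r>c}-b(-r-c)\mathbf 1_{r>-c}.$$
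Its vanishing for $r>c$ and its evenness on $[-c,c]$ together show that $b(r-c)$ is even in $r$. So $B$ is even. ∎

## 6. The functional equation

**Lemma 8.** If $s\le0$, then $Q_s$ has no zero in $\operatorname{Re}\lambda\ge-\frac12$. If $0<s<1$, then $Q_s$ has exactly one real zero $\lambda_0$. This zero is simple, $\lambda_0<\frac12$, and $Q_s$ has no other zero in $\operatorname{Re}\lambda\ge-\frac12$.

*Proof.* By (16), the zeros in this half-plane stay in a compact set, locally uniformly in $s$. Since $Q_0\equiv1$, there are none for small $|s|$. Putting $w=iy$ in (15) gives
$$|Q(-\tfrac12+iy)|^2=|Q(\tfrac12+iy)|^2-\zeta e^{-Ly^2/2}.\tag{17}$$

For $s<0$ we have $\zeta<0$, so there is no zero on the boundary line. By the argument principle, the number of zeros in the half-plane is constant in $s$. It is therefore zero.

For $0<s<1$, the analytic continuation is
$$Q(\lambda)=\frac s{\Gamma(1-s)}\int_0^\infty\big(1-e^{-\lambda\theta}g_s(\theta)\big)\theta^{-s-1}d\theta.$$
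Since $g_s>0$, we have $Q'>0$ on $\mathbb R$ and $Q(\pm\infty)=\pm\infty$. So there is a unique real zero $\lambda_0$, which is simple and continuous in $s$. The formula also gives $\operatorname{Re}Q(x+iy)>Q(x)$ for $y\ne0$.

Here $\zeta>0$. So (17) at $y=0$ and monotonicity give $Q(\frac12)>0$, that is, $\lambda_0<\frac12$. For $y\neq0$, equation (17) now gives
$$|Q(-\tfrac12+iy)|^2>Q(\tfrac12)^2-\zeta=Q(-\tfrac12)^2\ge0.$$
Hence $Q(\lambda)/(\lambda-\lambda_0)$ never vanishes on the boundary line. Apply the argument principle to this function as $s$ varies in $(0,1)$. ∎

### Proof of Theorem 2(b)

Put $a=\max(\lambda_0+\frac12,0)$ if $0<s<1$, and $a=0$ if $s\le0$. Define
$$H(w)=\log\Big(\frac{Q(w+\frac12)}{Q(w-\frac12)}\cdot\frac{w-a}{w+a}\Big).$$
By Lemma 8 and (16), there is a branch of $H$ that is holomorphic in $\operatorname{Re}w\ge0$ and is $O(1/|w|)$ at infinity. The only exception is $\lambda_0=-\frac12$. In that case $H$ has a logarithmic singularity at $0$, which does not affect the contour integrals below.

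By (17),
$$U(y):=H(iy)+H(-iy)=-\log\Big(1-\frac{\zeta e^{-Ly^2/2}}{|Q(\frac12+iy)|^2}\Big).\tag{18}$$
This function is even, has Gaussian tails, and has the sign of $s$.

Let $\operatorname{Re}w>0$. By Cauchy's formula, the integral of $H(iy)/(w-iy)$ against $dy/2\pi$ is $H(w)$, and that of $H(-iy)/(w-iy)$ is $0$. Also $\int_{-a}^a\frac{d\eta}{w-\eta}=\log\frac{w+a}{w-a}$. Therefore
$$\log Q(w+\tfrac12)-\log Q(w-\tfrac12)=\int\frac{\varrho(d\eta)}{w-\eta}\qquad(w>a).\tag{19}$$
By (16), the left side is $s/w+(s/12+2E)/w^3+O(w^{-4})$. Comparing coefficients gives (3). In particular $2a\le s<1$ when $s>0$.

Next we show that
$$\log Q(\tfrac12+w)=\int\psi(1+w-\eta)\,\varrho(d\eta)\qquad(\operatorname{Re}w>a-1).$$
Both sides are holomorphic in this half-plane. Their difference is $1$-periodic, by (19) and the relation $\psi(1+x)-\psi(x)=1/x$. Both sides equal $s\log w+o(1)$ as $w\to+\infty$, so the difference vanishes.

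Thus $Q(\frac12+w)Q(\frac12-w)=e^{\Psi(w)}$ for $|\operatorname{Re}w|<1-a$. Now (18) is the first equation in (2). If $a>0$, then $Q(a-\frac12)=0$, and (15) at $w=a$ is the second. ∎

## 7. Uniqueness and the formula for all real $s$

Put $k(y)=2\operatorname{Re}\psi(1+iy)$ and $(k*V)(y)=\int k(y-y')V(y')\,dy'/2\pi$. For $s<0$, let $V=-U>0$. Then (2) and (3) read
$$\log(e^V-1)+\tfrac12Ly^2-k*V=\log|\zeta|,\tag{20}$$
$$\int V\frac{dy}{2\pi}=-s,\qquad E+\frac s{24}=\frac12\int y^2V\frac{dy}{2\pi}.$$

### Proof of Theorem 2(c)

**Uniqueness.** We use a convex functional, as in Yang and Yang [YY]. For positive continuous $V$ with Gaussian tails, define
$$I_L(V)=\int\Big(\Phi(V)+\tfrac12Ly^2V-\tfrac12V\,(k*V)\Big)\frac{dy}{2\pi},\qquad\Phi(v)=\int_0^v\log(e^r-1)\,dr.$$
The function $\Phi$ is strictly convex. The standard integral for $\psi$ gives
$$k(y)=k(0)+2\int_0^\infty\frac{1-\cos ty}{e^t-1}\,dt.$$
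Hence, whenever $\int D=0$,
$$\iint k(y-y')D(y)D(y')\,dy\,dy'=-2\int_0^\infty\frac{|\int e^{ity}D(y)\,dy|^2}{e^t-1}\,dt\le0.$$

Suppose that $V$ solves (20) with any constant on the right, and that $\tilde V\ne V$ has the same mass. The two convexity statements give
$$I_L(\tilde V)-I_L(V)>\text{const}\cdot\int(\tilde V-V)=0.$$
So every solution is the unique minimizer at its mass. This proves uniqueness.

**Convergent series.** Rescale by $u(v)=U(v/\sqrt L)$. Work in the Banach space of even continuous complex functions with norm $|u|_*=\sup_ve^{v^2/4}|u(v)|$. Put
$$\mathcal J_Lu(v)=(k*U)(v/\sqrt L)-(k*U)(0).$$
Since $k''$ is bounded and $k*U$ is even,
$$|\mathcal J_Lu(v)|\le CL^{-3/2}|u|_*\,v^2.\tag{21}$$
With $a=0$, equation (2) becomes
$$u=-\log\big(1-ze^{-v^2/2-\mathcal J_Lu}\big).\tag{22}$$

Fix $L_0>0$, and choose $r>0$ with $CL_0^{-3/2}r\le\frac18$. For $L\ge L_0$, the right side of (22) is holomorphic on $\{|z|<\frac12,\ |u|_*<r\}$ and has norm at most $2|z|$. By Cauchy's estimates, it is a contraction of the ball $|u|_*\le r/2$ for $|z|<z_0$, where $z_0$ depends only on $L_0$. Its fixed point $u_z=ze^{-v^2/2}+O(z^2)$ is holomorphic in $z$. Put
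$$\tau_L(z)=\int u_z\frac{dv}{2\pi},\qquad e_L(z)=-\frac12\int v^2u_z\frac{dv}{2\pi}.$$

For small $z<0$ the fixed point is real and negative. By uniqueness, it is the solution of Theorem 2(b) with $s=\tau_L(z)/\sqrt L$. Hence
$$L^{3/2}\big(E_L(s)+s/24\big)=e_L(z)\quad\text{at }s=\tau_L(z)/\sqrt L.\tag{23}$$
By analyticity, (23) holds for all small complex $z$. Since $\tau_L'(0)=(2\pi)^{-1/2}\ne0$, it parametrizes $E_L$ near $0$. ∎

### Proof of Theorem 1(c)

By Brownian scaling, $K_s$ is unitarily equivalent to the operator with kernel $\big(L\int_0^1e^{\sqrt L(\beta-h)}\big)^s$ over bridges of unit length. In Hilbert–Schmidt norm, this kernel is $C^1$ in $L$ and holomorphic in $s$. So $\kappa_L(s)$ is $C^1$ in $L$, and $\partial_L\kappa_L(s)$ is real analytic in $s$. Both sides of (1) are therefore real analytic, and it suffices to treat $s<0$.

Let $V_{s,L}$ be the solution of (20), and put $\mathcal F(s,L)=I_L(V_{s,L})$. By (16) and (18), both $V$ and $\partial_sV$ have Gaussian bounds, locally uniformly in $s$. By (20), $\Phi'(V)=O(1+y^2)$. We may therefore differentiate under the integral:
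$$\partial_s\mathcal F=\log|\zeta|\int\partial_sV\,\frac{dy}{2\pi}=-\log|\zeta|.$$
As $s\uparrow0$, equation (18) gives $V\le C|s|e^{-Ly^2/4}$, so $\mathcal F\to0$. Hence
$$\mathcal F(s,L)=\int_0^s\log\frac{\Gamma(-r)\,\kappa_L(r)}{\sqrt{2\pi L}}\,dr.$$
In particular $\mathcal F$ is differentiable in $L$.

By minimality, for every $L'>0$,
$$\mathcal F(s,L')\le I_{L'}(V_{s,L})=\mathcal F(s,L)+(L'-L)\big(E_L(s)+s/24\big).$$
Letting $L'\to L$ from both sides gives $\partial_L\mathcal F=E_L(s)+s/24$. This is (1). ∎

## 8. Proof of Theorem 3

**The limit function.** We first check that (4) defines a locally Lipschitz function on $\mathbb R$. For $z\le1$, let $u_z^\infty(v)=-\log(1-ze^{-v^2/2})$. Then
$$\int u_z^\infty\frac{dv}{2\pi}=\frac{\mathrm{Li}_{3/2}(z)}{\sqrt{2\pi}},\qquad\int v^2u_z^\infty\frac{dv}{2\pi}=\frac{\mathrm{Li}_{5/2}(z)}{\sqrt{2\pi}}.$$

On the first branch, $\partial_zu_z^\infty=(e^{v^2/2}-z)^{-1}>0$. So $\tau$ increases strictly from $-\infty$, and $d\mathcal G/d\tau$ is bounded when $z$ is bounded.

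On the second branch,
$$\mathrm{Li}_{1/2}(e^{-\ell^2/2})\le\int_0^\infty x^{-1/2}e^{-x\ell^2/2}dx=\frac{\sqrt{2\pi}}\ell.$$
Hence $d\tau/d\ell=2-\ell\,\mathrm{Li}_{1/2}(z)/\sqrt{2\pi}\ge1$, while $d\mathcal G/d\ell$ is locally bounded. The two branches meet at $z=1$, which proves the claim.

**Convergence.** Let $s=\tau/\sqrt L$ with $\tau$ bounded. Take $L$ so large that $|s|\le\frac12$, and hence $a\le\frac14$. The measure $\varrho$ has constant sign, so its total variation is $|s|$. The function $\Psi$ is even, and $\psi''$ is bounded on $\operatorname{Re}x\ge\frac12$. Therefore
$$|\Psi(w)-\Psi(0)|\le C|s|\,|w|^2\qquad(|\operatorname{Re}w|\le\tfrac14).\tag{24}$$

Put $z=\zeta e^{-\Psi(0)}$, which is at most $1$ by (17). Put $\varepsilon=2C|s|/L=O(L^{-3/2})$. By (2) and (24), the value $U(v/\sqrt L)$ lies between $u_z^\infty(v\sqrt{1-\varepsilon})$ and $u_z^\infty(v\sqrt{1+\varepsilon})$.

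If $a=0$, set $\ell=0$. If $a>0$, set $\ell=\sqrt{-2\log z}$. In that case the second equation in (2), together with (24), gives $a\sqrt L=\ell\,(1+O(\varepsilon))$. In either case $(z,\ell)$ lies on the curve (4). Let $\tau'$ be its parameter value.

Now apply (3). The two terms in $\tau'$ have the same sign, so $\tau=\tau'(1+O(\varepsilon))$. In particular $z$ and $\ell$ stay bounded. The second identity in (3) then gives
$$L^{3/2}\big(E_L(s)+s/24\big)=\mathcal G(\tau')+O(\varepsilon)=\mathcal G(\tau)+O(L^{-3/2}).$$

**Cumulants.** By (21) and (22), $|u_z-u_z^\infty|_*=O(L^{-3/2})$, uniformly for complex $|z|<z_0$. So every Taylor coefficient of $\tau_L$ and $e_L$ converges to the corresponding coefficient on the first branch of (4). Inverting the series in (23) gives $L^{(3-k)/2}c_k(L)\to\mathcal G^{(k)}(0)$ for $k\ge2$. ∎
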